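\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tcolorbox,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\gr}{\mathrm{graph}}
\newcommand{\ent}{\mathbf H}
\newcommand{\info}{\mathbf I}
\newcommand{\dist}{\mathbf d}
\newcommand{\test}{\mathsf{Test}}
\newcommand{\bG}{\overline G}

\title{Low Soundness Homomorphism Testing for All Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
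\maketitle

We determine which families of finite abelian groups admit constant-query homomorphism tests in the low-soundness regime. An explicit rank parameter $t$ of the family decides this: $t$ queries are necessary and $t+6$ suffice. The domain may even be non-abelian. Mittal and Roy had given such tests for cyclic groups and for some pairs in which one side has rank one.

\medskip
Quantitatively, if all homomorphisms have order dividing $m$, then a function passing our $4$-query test with probability $\delta$ has agreement $(\delta/2)^{O(\log^2m)}$ with a homomorphism. Over $\F_p$ the exponent is $O(\min\{\log p,\log(2/\delta)\})$. When $m$ is a power of two, no $k$-query test has exponent better than $\Omega((\log m)/k)$.

\medskip
The main ingredient is an entropic Freiman--Ruzsa theorem for random dilates, whose constant does not depend on the group. It also proves Marton's conjecture in $m$-torsion groups with exponent $O(\log m)$, which is optimal. The exponents previously available were $O(m^3)$, due to Gowers, Green, Manners and Tao, and $O(\log m\cdot\log\log 3K)$ for doubling $K$, from work of Raghavan.

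\section{Introduction}

A homomorphism test reads a few values of a function $f:G\to H$ and tries to decide whether $f$ resembles a homomorphism. The first example is the test $f(x)f(y)=f(xy)$ of Blum, Luby and Rubinfeld (BLR)~\cite{BLR}. Throughout, $G$ is a finite group and $H$ is a finite abelian group. We write
\[
\agr(f,\varphi)=\Pr_{x\sim G}[f(x)=\varphi(x)],\qquad \alpha(f)=\max_{\varphi\in\Hom(G,H)}\agr(f,\varphi).
\]

\begin{definition}
A \emph{$k$-query test} for $\Hom(G,H)$ is a randomized, possibly adaptive, algorithm that reads at most $k$ values of $f$ and always accepts homomorphisms. It has \emph{soundness} $\varepsilon(\cdot)$ if every $f$ accepted with probability at least $\delta$ has $\alpha(f)\ge\varepsilon(\delta)$. A family of pairs $(G,H)$ is \emph{$k$-testable} if all its pairs have $k$-query tests with a common soundness function $\varepsilon:(0,1]\to(0,1]$.
\end{definition}

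\paragraph{High Soundness Regime} For $\delta>7/9$, the BLR test is sound for all finite groups~\cite{BCLR}. The same paper shows that at $\delta=7/9$ it already fails on cyclic groups.

\paragraph{Low Soundness Regime} For small $\delta$, linear maps $\F_q^n\to\F_q$ are handled by H{\aa}stad and Wigderson~\cite{HW} and by Kiwi~\cite{Kiwi}, whose test uses random non-zero coefficients. Mittal and Roy~\cite{MR} developed a framework based on the moments $\sum_\varphi\agr(f,\varphi)^k$. Their main theorem gives tests for linear maps $\F_q^n\to\F_q$ and $\F_q\to\F_q^n$, for $\Z_n\to\Z_{n'}$, and for $\Z_{p^r}\to H$ when the number of queries exceeds the $p$-rank of $H$ by two. They pose the problem of identifying the testable pairs of groups.

\paragraph{Groups of Large Rank} When both groups have large rank, the known route is Samorodnitsky's reduction~\cite{Sam} to a Freiman--Ruzsa theorem. Suppose $|A+A|\le K|A|$ in a group of exponent $m$. Gowers, Green, Manners and Tao~\cite{GGMT1,GGMT2} cover $A$ by $(2K)^{O(m^3)}$ cosets of a subgroup of size at most $|A|$. Raghavan's theorem~\cite{Rag} on convex coset progressions gives $(2K)^{O(\log m\cdot\log\log 3K)}$ cosets, after passing to the subgroup generated by the progression. These exponents are inherited by the test for $\F_p^n\to\F_p^{n'}$, and they deteriorate with $p$. Karthik and Khot~\cite{KK} study a related problem over large prime fields. To our knowledge, there was no general result for groups whose rank and exponent both grow.

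\subsection{Our Contribution}

Let $N$ be the subgroup of $G$ generated by the commutators and the $\exp(H)$-th powers. Every homomorphism to $H$ factors through the abelian group $\bG=G/N$. Let $m$ be the exponent of $\bG$. We assume $m\ge2$, since otherwise zero is the only homomorphism and one query suffices. For a prime $p$ and an integer $d\ge0$, put
\[
r(p,d)=\text{the number of cyclic factors of order greater than $p^d$ in the $p$-part of $\bG$}.
\]
The pair $(G,H)$ has \emph{type $(t,d)$} if $r(p,d)\le t$ for every prime $p$. Every pair has type $(0,d)$ for some $d\le\log m$, and if $G$ has $t$ generators then the pair has type $(t,0)$. Logarithms are to base $2$.

Our test has the form proposed in~\cite{MR}: sample a tuple and check that some homomorphism explains the answers. Set $s=t+2$ if $t\ge1$, and $s=0$ if $t=0$.

\begin{tcolorbox}[colframe=teal,colback=white,title={$\test_t(G,H)$}]
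\begin{itemize}
\item Sample $z_1,\dots,z_s\in G$ uniformly. Let $W=N\langle z_1,\dots,z_s\rangle$ and $Q=G/W$.
\item Sample units $u_1,\dots,u_4\in\Z_m^\times$ uniformly.
\item Sample $(x_1,\dots,x_4)\in G^4$ uniformly subject to $\sum_i u_i\,(x_iW)=0$ in $Q$.
\item Accept if some homomorphism agrees with $f$ at all the $z_i$ and $x_i$.
\end{itemize}
\end{tcolorbox}

\subsubsection{Homomorphism Testing}

\begin{theorem}[Testing with any abelian target]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $(G,H)$ have type $(t,d)$, and let $k=s+4\le t+6$. If $f$ passes the $k$-query test $\test_t(G,H)$ with probability $\delta>0$, then
\[
(\delta/2)^{C(d+1)L}\ \le\ \alpha(f)\ \le\ \delta^{1/k},\qquad\text{where } L=\log\min\{m,\,2/\delta\}.
\]
If every prime factor of $m$ exceeds $(2/\delta)^C$, then $L$ may be replaced by $1$. If $d=0$, then $\alpha(f)\ge\delta/\zeta(2)$.
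\end{theorem}

\begin{table}[h]
\centering\small
\begin{tabular}{cccc}
\toprule
$G$ & $H$ & Queries & Soundness\\
\midrule
any finite group & any abelian group & $4$ & $(\delta/2)^{O(\log^2m)}$\\[2pt]
any finite group & squarefree exponent & $4$ & $(\delta/2)^{O(\min\{\log m,\,\log(2/\delta)\})}$\\[2pt]
$\F_p^n$ & $\F_p^{n'}$ & $4$ & $(\delta/2)^{O(\min\{\log p,\,\log(2/\delta)\})}$\\[2pt]
$t$ generators & any abelian group & $t+6$ & $\delta/\zeta(2)$\\
\bottomrule
\end{tabular}
\caption{Special cases of Theorem~\ref{thm:main}. All implied constants are absolute.}
\end{table}

As in~\cite{MR}, the guarantee is two-sided. Running the test $j$ times replaces $\delta$ by $\delta^{1/j}$ in both bounds, which trades queries for soundness. For $t=0$, three queries suffice for the lower bound (Remark~\ref{rem:three}).

The gain over~\cite{MR} is in the range of groups. On their own pairs their exponents are sharper than ours, and we improve them only for $\Z_{p^r}\to H$ (Remark~\ref{rem:chain}). We treat group homomorphisms, which are the same as $\F_q$-linear maps only for prime $q$. Polynomial soundness over fields of size $(2/\delta)^C$ is familiar from low-degree testing~\cite{RS,AS}; our interest is in the absence of any such restriction.

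\subsubsection{Lower Bounds and a Classification}

For a family $\mathcal F$ of pairs, define
\[
t(\mathcal F)=\sup_p\ \inf_d\ \sup_{(G,H)\in\mathcal F}r(p,d)\ \in\{0,1,\dots,\infty\}.
\]

\begin{theorem}[Classification]\label{thm:class}
If $\mathcal F$ is $k$-testable, then $k\ge t(\mathcal F)$. If $t(\mathcal F)$ is finite, then $\mathcal F$ is $(t(\mathcal F)+6)$-testable.
\end{theorem}

For example, the pairs $(\F_p^n,\F_p^{n'})$, over all primes and dimensions together, form a testable family. The pairs $(\Z_{2^j}^n,\Z_{2^j})$ do not, for any constant number of queries. The dependence on $m$ in Theorem~\ref{thm:main} is also necessary, up to the square.

\begin{theorem}[The exponent must grow]\label{thm:exp}
Let $G=H=\Z_{2^j}^n$ and $1\le\ell\le n-k$, and put $\delta=2^{-(k+2)\ell}$. Every $k$-query test accepts, with probability at least $\delta$, some $f$ with $\alpha(f)\le\delta^{(j-1)/(k+2)}$.
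\end{theorem}

\subsubsection{Marton's Conjecture with the Optimal Exponent}

The tool behind these results has the following consequence.

\begin{theorem}\label{thm:marton}
Let $A$ be a finite non-empty subset of an abelian group $\Gamma$ with $m\Gamma=0$, where $m\ge2$. If $|A+A|\le K|A|$, then $A$ is covered by $(2K)^{O(\log m)}$ cosets of a subgroup of size at most $|A|$.
\end{theorem}

The order $\log m$ is best possible. The box $\{1,\dots,\lfloor\sqrt p\rfloor\}^n\subseteq\F_p^n$ has doubling at most $K=2^n$. A subspace no larger than the box has dimension at most $n/2$, so at least $\lfloor\sqrt p\rfloor^{n/2}=K^{\Omega(\log p)}$ of its cosets are needed when $p\ge5$.

\subsection{Technical Overview}

The points $z_i$ remove the $t$ long cyclic factors at each prime. What remains is a measure on $Q\times H$ that has large additive energy and is invariant under units. Following~\cite{Sam}, we apply the Balog--Szemer\'edi--Gowers theorem to get a set $B$ of small doubling. Invariance then shows that $B+uB$ is small for every unit $u$.

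\paragraph{Dilates in place of torsion} The central step shows that such a set is close to a subgroup, with a loss independent of $m$. We use the decrement strategy and the fibring inequality of~\cite{GGMT1}. Raghavan~\cite{Rag} observed that if fibres give no decrement, then the entropy of an $n$-fold sum grows only like $\log n$. We extend this to sums with arbitrary coefficients.

The new step is the way a decrement is obtained from slow growth. We apply a random matrix in $\mathrm{GL}_n(\Z_m)$ to $n$ independent copies of the variable and reveal the coordinates one at a time. Their conditional entropies decrease, and the first $n/2$ of them lie in a window of length $O(\log n)$ times the doubling. So two consecutive ones nearly coincide. Row operations preserve the law of the matrix, and this turns the coincidence into a decrement. Here $n=1024$ for every group, whereas~\cite{GGMT2} uses an $m\times m$ array. The construction resembles polarization with random kernels~\cite{Ari,GRY}. A pigeonhole argument on successive entropy increments also appears, for a different sequence, in~\cite{PRS}.

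\paragraph{From a subgroup to a homomorphism} A subgroup of $Q\times H$ need not be close to the graph of a homomorphism: consider $\{(2x,x)\}\le\Z_{2^j}^2$. We show that all such defects lie in a direct summand of $H$ of small rank, and we guess that part of the homomorphism at random. This is where $d$ enters. The same example gives the lower bounds.

\subsection{Outline}

Section~\ref{sec:test} reduces the test to a statement about measures. Section~\ref{sec:entropy} proves the entropy theorem. Section~\ref{sec:subgroup} applies it to sets and measures, and proves Theorem~\ref{thm:marton}. Section~\ref{sec:round} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves Theorems~\ref{thm:class} and~\ref{thm:exp}.

\subsection{Prelims}

For an abelian group $\Gamma$, we write $\Gamma_p$ for its $p$-part and $\Gamma[n]$ for its $n$-torsion. A \emph{unit} is an element of $\Z_m^\times$. For an integer $a$ and a set $B$, $aB$ is the dilate $\{ab:b\in B\}$. We write $\ent$ for Shannon entropy, $\info$ for mutual information, and $U_B$ for a uniform element of $B$. The Ruzsa distance is $\dist[X;Y]=\ent(X'-Y')-\frac12\ent(X)-\frac12\ent(Y)$, where $X',Y'$ are independent copies of $X,Y$.

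\begin{fact}[See \cite{Tao} and {\cite[Appendix A]{GGMT1}}]\label{fact:ent}
The distance $\dist$ is non-negative and symmetric, and satisfies the triangle inequality. If $\dist[X;X]=0$, then $X$ is uniform on a coset of a subgroup. For independent $X,Y,Z$,
\begin{equation}\label{eq:kv}
0\le\ent(X+Y+Z)-\ent(X+Y)\le\ent(X+Z)-\ent(X).
\end{equation}
\end{fact}

\begin{fact}[See \cite{TV}]\label{fact:sets}
Let $A,B$ be finite non-empty subsets of an abelian group, and let $K\ge1$.
\begin{enumerate}
\item (Pl\"unnecke--Ruzsa) If $|B+B|\le K|B|$ or $|B-B|\le K|B|$, then a sum of $i$ copies of $B$ and $j$ copies of $-B$ has size at most $K^{i+j}|B|$.
\item (Ruzsa covering) If $|A+B|\le K|B|$, then $K$ translates of $B-B$ cover $A$.
\item (Balog--Szemer\'edi--Gowers) If $a_1+a_2=a_3+a_4$ has at least $|A|^3/K$ solutions in $A$, then some $B\subseteq A$ has $|B|\ge(2K)^{-O(1)}|A|$ and $|B-B|\le(2K)^{O(1)}|B|$.
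\end{enumerate}
\end{fact}

\section{A General Test}\label{sec:test}

Fix $f$ and put $\alpha=\alpha(f)$. Let $\delta_z$ be the acceptance probability of $\test_t$ given $z=(z_1,\dots,z_s)$. Homomorphisms are clearly always accepted.

\begin{lemma}[Upper bound]\label{lem:upper}
The test accepts with probability at least $\alpha^{s+4}$.
\end{lemma}
\begin{proof}
Let $A\subseteq G$ be the set where $f$ agrees with a best homomorphism. All the $z_i$ lie in $A$ with probability $\alpha^s$. Given $z$, let $g(y)$ be the density of $A$ in the coset $y\in Q$, and let $\tilde g(y)=\E_ug(uy)$. This function is real and even, so its Fourier coefficients are real. All the $x_i$ lie in $A$ with probability
\[
\E_{y_1+\dots+y_4=0}\ \prod_i\tilde g(y_i)=\sum_\chi\widehat{\tilde g}(\chi)^4\ge\big(\E\tilde g\big)^4=\alpha^4.\qedhere
\]
\end{proof}

\paragraph{The measure of a function} Suppose $\delta_z>0$, and fix a homomorphism $\varphi_z$ that agrees with $f$ on $z$. Call $(y,h)\in Q\times H$ \emph{admissible} if $\theta(y)=h$ for some $\theta\in\Hom(Q,H)$. Admissible pairs lie in $Q\times H[m]$, and multiples of them are admissible. Define
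\[
\nu(y,h)=\Pr_{x\sim G}\big[xW=y,\ f(x)-\varphi_z(x)=h\big]
\]
for admissible pairs and $\nu(y,h)=0$ otherwise. Let $\mu(y,h)=\E_u\nu(uy,uh)$, the average being over units. Then $\mu$ is supported on admissible pairs, and
\begin{equation}\label{eq:mu}
\mu(uy,uh)=\mu(y,h)\ \text{ for all units }u,\qquad\sum_h\mu(y,h)\le\frac1{|Q|}\ \text{ for all }y\in Q.
\end{equation}
Write $\mu^{*j}$ for the $j$-fold convolution of $\mu$.

\begin{lemma}[Test passing probability]\label{lem:measure}
We have $\delta_z\le|Q|\,\mu^{*4}(0)$. Also $\mu(\gr\,\theta)\le\alpha$ for every $\theta\in\Hom(Q,H)$.
\end{lemma}
\begin{proof}
Suppose $\varphi$ explains all the answers. Then $\varphi-\varphi_z$ vanishes on $W$, so it is a homomorphism on $Q$. Hence the four pairs $v_i=(x_iW,\,f(x_i)-\varphi_z(x_i))$ are admissible and satisfy $\sum u_iv_i=0$. Given the $u_i$, each such quadruple occurs with probability $|Q|\prod_i\nu(v_i)$. Summing and averaging over the $u_i$ gives the first claim.

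The graph of $\theta$ is a subgroup of admissible pairs. Therefore $\mu(\gr\,\theta)=\nu(\gr\,\theta)=\agr(f,\varphi_z+\theta)$, where $\theta$ is viewed as a map on $G$.
\end{proof}

\begin{lemma}[Removing the long factors]\label{lem:J}
Fix $d$, let $\mathcal P$ be the set of primes with $r(p,d)\le t$, and put $J(z)=\prod_{p\in\mathcal P}|p^dQ_p|$. Then $\E_zJ(z)\le\zeta(2)$.
\end{lemma}
\begin{proof}
The group $B=\bigoplus_{p\in\mathcal P}p^d\bG_p$ has $t$ generators. If $t=0$, then $J=1$. Otherwise, let $b_i$ be the image of $z_i$ under the natural surjection $G\to B$. The group $\bigoplus_{p\in\mathcal P}p^dQ_p$ is a quotient of $B/\langle b_1,\dots,b_s\rangle$. So $J$ is at most the number of characters of $B$ that are trivial on every $b_i$. A character of order $n$ has this property with probability $n^{-s}$, and there are at most $n^t$ such characters. Thus $\E J\le\sum_nn^{t-s}=\zeta(2)$.
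\end{proof}

These lemmas already settle the case $d=0$ of Theorem~\ref{thm:main}. Every admissible pair lies on a graph, so $\mu\le\alpha$ pointwise and $\delta_z\le|Q|\alpha$. For type $(t,0)$ we have $J=|Q|$, and hence
\begin{equation}\label{eq:d0}
\delta\le\zeta(2)\,\alpha.
\end{equation}

\begin{remark}\label{rem:chain}
For $G=\Z_{p^r}$ and any $H$, one can simply check $k\ge2$ uniform points for consistency. One of the points generates a subgroup containing the others, so its value determines theirs. A union bound over that point gives $\alpha^k\le\delta\le k\alpha^{k-1}$. In~\cite{MR} the exponent $k-1$ is reduced by the $p$-rank of $H$.
\end{remark}

\section{Entropy and Random Dilates}\label{sec:entropy}

Let $\Gamma$ be a finite abelian group with $m\Gamma=0$. For a $\Gamma$-valued random variable $X$, define
\[
\sigma(X)=\E_{u\in\Z_m^\times}\dist[X;uX].
\]

\begin{theorem}\label{thm:entropy}
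There is a subgroup $V\le\Gamma$ with $\dist[X;U_V]\le2^{17}\sigma(X)$.
\end{theorem}

\paragraph{Ensembles} An \emph{ensemble} is a $\Gamma$-valued random variable $X$ together with a finitely-valued \emph{label} $\omega$. We regard it as the random distribution $X_\omega=(X\mid\omega)$. Entropies and mutual informations of ensembles are always conditioned on all labels involved. Independent copies have independent labels, and $\dist[X;Y]$ means $\E_{\omega,\omega'}\dist[X_\omega;Y_{\omega'}]$. By averaging, the triangle inequality and \eqref{eq:kv} remain true. An ordinary random variable is an ensemble with a constant label.

An ensemble is \emph{invariant} if, for every unit $u$, the random distributions $uX_\omega$ and $X_\omega$ have the same law. In particular, signs do not affect the entropy of a sum of independent invariant ensembles. If $A,B$ are independent and invariant, then so is $A+B$. So is the \emph{fibre} ensemble, which is $A$ labelled by both labels and the value of $A+B$.

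For an ordinary variable $Y$, let $Y^\circ$ be $uY$, labelled by an independent uniform unit $u$. It is invariant, and
\begin{equation}\label{eq:circ}
\dist[Y^\circ;Y^\circ]=\dist[Y;Y^\circ]=\sigma(Y),\qquad\dist[X;Y^\circ]=\dist[X;Y]\ \text{ for invariant }X.
\end{equation}

\begin{proposition}[Decrement]\label{prop:dec}
Let $X$ be an invariant ensemble and let $\kappa=\dist[X;X]$. There is an invariant ensemble $Y$ with
\[
\dist[Y;Y]\le(1-2^{-10})\kappa\qquad\text{and}\qquad\dist[X;Y]\le108\kappa.
\]
\end{proposition}

We may assume $\kappa>0$. Put $n=2^{10}$, and let $X_0,X_1,\dots,X_n$ be independent copies of $X$.

\subsection{Slow growth of linear combinations}

\begin{lemma}\label{lem:growth}
Either the conclusion of Proposition~\ref{prop:dec} holds, or for all $a_1,\dots,a_n\in\Z_m$,
\begin{equation}\label{eq:growth}
\ent(X_0+a_1X_1+\dots+a_nX_n)\le\ent(X)+36\kappa.
\end{equation}
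\end{lemma}
\begin{proof}
Let $S_j$ be a sum of $j$ independent copies of $X$, and let $h(j)=\ent(S_j)$. By \eqref{eq:kv}, $h$ is non-decreasing and concave. Put $\kappa_j=\dist[S_j;S_j]=h(2j)-h(j)$.

Let $A,B,A',B'$ be independent copies of $S_j$, and let $F_j$ be the fibre ensemble of $A$ given $A+B$. Then $\ent(F_j)=2h(j)-h(2j)$. By the chain rule,
\begin{align*}
2h(2j)=\ent(A-A',B-B')&\ge h(4j)+\ent(A-A'\mid A+B,\,A'+B')\\
&=h(4j)+\dist[F_j;F_j]+\ent(F_j).
\end{align*}
This is the fibring inequality
\begin{equation}\label{eq:fib}
\kappa_{2j}+\dist[F_j;F_j]\le2\kappa_j.
\end{equation}
Dropping the conditioning on $A+B$, and using $h(j+1)-h(j)\le\kappa$, we also get
\begin{equation}\label{eq:fibdist}
\dist[X;F_j]\le h(j+1)-\tfrac12h(1)-\tfrac12\ent(F_j)\le\kappa+\tfrac12\big(h(2j)-h(1)\big).
\end{equation}

Let $i$ be the least index in $\{0,\dots,9\}$ with $\dist[F_{2^i};F_{2^i}]\le(1-1/n)\kappa$, and let $i=10$ if there is none. By \eqref{eq:fib} and induction,
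\[
\kappa_{2^\ell}\le(1-1/n)\kappa+2^\ell\kappa/n\le2\kappa\qquad(0\le\ell\le i).
\]
Hence $h(2^{i+1})-h(1)\le2(i+1)\kappa$. If $i\le9$, then \eqref{eq:fibdist} gives $\dist[X;F_{2^i}]\le11\kappa$, and $Y=F_{2^i}$ proves the proposition.

So let $i=10$. Then $h(2n)\le h(1)+22\kappa$ and $h(2n)-h(n)\le2\kappa$. By concavity, $h(j+1)-h(j)\le2\kappa/n$ for $j\ge2n$. In particular, $h(6n)\le h(1)+30\kappa$.

Every $a\in\Z_m$ can be written as $u_1+u_2+u_3$, where each $u_\ell$ is a unit or zero. Indeed, by the Chinese remainder theorem $a$ is a sum of two units unless $m$ is even and $a$ is odd, and in that case $a-1$ is. Let $T=T_1+T_2+T_3$, where the $T_\ell$ are fresh independent copies of $S_{2n}$. The variables $T_\ell+u_\ell X$ are independent given $X$ and the labels, and their sum is $T+aX$. Therefore
\[
\ent(T+aX)-\ent(T)=\info(X;T+aX)\le\sum_{\ell=1}^3\info(X;T_\ell+u_\ell X)\le3\big(h(2n+1)-h(2n)\big)\le\frac{6\kappa}n,
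\]
where we used invariance to remove the units. Applying \eqref{eq:kv} repeatedly gives
\[
\ent\Big(T+\sum_{j=1}^na_jX_j\Big)\le h(6n)+6\kappa\le h(1)+36\kappa.
\]
Since $T$ has a copy of $X$ as an independent summand, \eqref{eq:growth} follows.
\end{proof}

\subsection{A random change of basis}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
We may assume \eqref{eq:growth}. Put $h=\ent(X)$ and $E=36\kappa$. Choose $M\in\mathrm{GL}_n(\Z_m)$ uniformly and independently of everything else, and add it to the labels. Define
\[
Z_j=\sum_{i=1}^nM_{ji}X_i,\qquad\Delta_j=\ent(Z_j\mid Z_1,\dots,Z_{j-1}).
\]
Since $M$ is invertible, $\sum_j\Delta_j=nh$. By \eqref{eq:growth}, $\Delta_1\le h+E$. A fixed invertible row operation preserves the law of $M$ and does not change the information in the labels. Hence, for $j<n$,
\begin{equation}\label{eq:row}
\ent(Z_{j+1}+aZ_j\mid Z_1,\dots,Z_{j-1})=\Delta_j\qquad\text{for every }a\in\Z_m.
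\end{equation}
Taking $a=0$ shows that $\Delta_{j+1}\le\Delta_j$. Thus $nh\le\frac n2(h+E)+\frac n2\Delta_{n/2+1}$, that is, $\Delta_{n/2+1}\ge h-E$. So some $j\le n/2$ satisfies
\begin{equation}\label{eq:flat}
\Delta_j-\Delta_{j+1}\le4E/n,\qquad\Delta_{j+1}\ge h-E.
\end{equation}

Let $\Omega$ consist of $M$, the labels of $X_1,\dots,X_n$, and $Z_1,\dots,Z_{j-1}$. Write $Z=Z_j$ and $A=Z_{j+1}$. For each value $w$ of $(\Omega,Z)$, let $Y_w$ be the ordinary random variable $A$ conditioned on $w$. We bound $\sigma(Y_w)$ by adapting the proof of the entropic Balog--Szemer\'edi--Gowers lemma~\cite{Tao,GGMT1}.

Let $A'$ be a conditionally independent copy of $A$ given $(\Omega,Z)$. Fix a unit $u$ and put $D=A-uA'$. By submodularity,
\[
\ent(D\mid\Omega)\le\ent(D,A\mid\Omega)+\ent(D,A+Z\mid\Omega)-\ent(D,A,A+Z\mid\Omega).
\]
The pair $(D,A)$ is equivalent to $(A,A')$, and the pair $(D,A+Z)$ is equivalent to $(A'+u^{-1}Z,\,A+Z)$. By \eqref{eq:row}, each of the first two terms is therefore at most $2\Delta_j$. The triple is equivalent to $(Z,A,A')$, so the last term equals $\Delta_j+2\Delta_{j+1}$. It follows that
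\[
\E_w\dist[Y_w;uY_w]=\ent(D\mid\Omega,Z)-\Delta_{j+1}\le3(\Delta_j-\Delta_{j+1})\le12E/n.
\]
Averaging over $u$ gives $\E_w\sigma(Y_w)\le12E/n$. By \eqref{eq:growth} and \eqref{eq:flat},
\[
\E_w\dist[X;Y_w]\le\ent(X_0-A)-\tfrac12h-\tfrac12\Delta_{j+1}\le\tfrac32E.
\]
Divide these two non-negative quantities by their bounds and add them. For some $w$ the sum is at most $2$, and then
\[
\sigma(Y_w)\le\frac{24E}n=\frac{864}{1024}\,\kappa,\qquad\dist[X;Y_w]\le3E=108\kappa.
\]
By \eqref{eq:circ}, the ensemble $Y=Y_w^\circ$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Write $\sigma=\sigma(X)$. Start from $X^\circ$ and iterate Proposition~\ref{prop:dec}. By \eqref{eq:circ} and the triangle inequality, we obtain ensembles $X^{(i)}$ with
\[
\epsilon_i:=\dist[X^{(i)};X^{(i)}]\le(1-2^{-10})^i\sigma,\qquad\dist[X;X^{(i)}]\le(1+108\cdot2^{10})\sigma\le2^{17}\sigma.
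\]
Conditioning $X^{(i)}$ on a suitable value of its label gives an ordinary variable $Y_i$ with $\dist[Y_i;X^{(i)}]\le\epsilon_i$. Then $\dist[Y_i;Y_i]\le2\epsilon_i$ and $\dist[X;Y_i]\le2^{17}\sigma+\epsilon_i$. The distributions on $\Gamma$ form a compact set on which $\dist$ is continuous. A limit point $Y$ of the $Y_i$ has $\dist[Y;Y]=0$, so it is uniform on a coset of a subgroup $V$. Finally, $\dist[X;U_V]=\dist[X;Y]\le2^{17}\sigma$.
\end{proof}

\section{Finding a Subgroup}\label{sec:subgroup}

\subsection{The cost of a dilate}

Let $B\subseteq\Gamma$ be non-empty with $|B-B|\le K|B|$ and $K\ge2$, and put $S=B-B$. Let $\cov(a)$ be the least number of translates of $S$ that cover $aS$. Define the \emph{cost} of $a\in\Z_m$ by
\[
c(a)=\log\big(K^5\cov(a)\big).
\]
The logarithmic bound below is in the spirit of Bukh's estimate for sums of dilates~\cite{Bukh}.

\begin{lemma}\label{lem:cost}
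\begin{enumerate}
\item We have $c(-a)=c(a)$, and both $c(a+b)$ and $c(ab)$ are at most $c(a)+c(b)$. For integers $i\ge0$, we have $c(i)=O(\log K\cdot\log(i+2))$.
\item Suppose $c(u)\le\gamma$ for all units $u$. Then some coset $V+v$ of a subgroup $V$ satisfies $|B\cap(V+v)|\ge2^{-O(\gamma)}\max\{|B|,|V|\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $S$ is symmetric, so $c(-a)=c(a)$. By Fact~\ref{fact:sets}, $|S+S+B|\le K^5|B|$, so $K^5$ translates of $S$ cover $S+S$. Hence $\cov(a+b)\le K^5\cov(a)\cov(b)$. Dilating a cover of $bS$ by $a$ shows that $\cov(ab)\le\cov(a)\cov(b)$. Since $c(0)=c(1)=5\log K$, the bound on $c(i)$ follows from the binary expansion of $i$.

For the second part, $-uB$ lies in a translate of $uS$. Thus $|B-uB|\le\cov(u)|B+S|\le2^\gamma|B|$, and $\sigma(U_B)\le\gamma$. Theorem~\ref{thm:entropy} gives a subgroup $V$ with $\ent(U_B-U_V)\le2^{17}\gamma+\frac12\log(|B||V|)$ for independent $U_B,U_V$. A most likely value $v$ of $U_B-U_V$ has probability at least $2^{-\ent(U_B-U_V)}$. That is,
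\[
|B\cap(V+v)|\ge2^{-2^{17}\gamma}\sqrt{|B||V|}.
\]
The left side is at most $\min\{|B|,|V|\}$, so $|B|$ and $|V|$ differ by a factor $2^{O(\gamma)}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marton}]
We may replace $\Gamma$ by the finite group generated by $A$. We have $|A-A|\le(2K)^2|A|$, so every unit has cost $O(\log(2K)\log m)$. Lemma~\ref{lem:cost} gives a set $A'=A\cap(V+v)$ with $|A'|\ge D^{-1}\max\{|A|,|V|\}$, where $D=(2K)^{O(\log m)}$. Since $|A+A'|\le KD|A'|$, Ruzsa covering shows that $KD$ cosets of $V$ cover $A$. If $|V|>|A|$, pass to a subgroup of $V$ with size in $(|A|/m,|A|]$. This multiplies the number of cosets by at most $mD$.
\end{proof}

\subsection{From many dilates to all dilates}

The test will give us only a dense set of cheap scalars. The next lemma reaches all the others. Write $e(x)=e^{2\pi\sqrt{-1}\,x}$.

\begin{lemma}\label{lem:scalars}
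Let $\Lambda\subseteq\Z_m$ have size at least $\eta m$, where $\eta>0$. Every $a\in\Z_m$ equals $\lambda_1\lambda_2+\lambda_3-\lambda_4+i$ for some $\lambda_1,\dots,\lambda_4\in\Lambda$ and some integer $0\le i<\lceil4\eta^{-5}\rceil$. If all prime factors of $m$ exceed $4\eta^{-4}$, we may take $i=0$.
\end{lemma}
\begin{proof}
Choose the $\lambda_j$ and $i$ independently and uniformly from their ranges. The probability that the expression equals $a$ is at least
\[
\frac1m\Big(1-\sum_{\xi\ne0}\big|\E e(\xi\lambda_3/m)\big|^2\cdot\big|\E e(\xi\lambda_1\lambda_2/m)\big|\cdot\big|\E e(\xi i/m)\big|\Big).
\]
By Parseval's identity, the first factors sum to at most $1/\eta$. So it suffices to bound the product of the other two by $\eta/2$.

Write $\xi/m=b/n$ in lowest terms. If $n\le4\eta^{-4}$, summing a geometric series bounds the third factor by $n/(8\eta^{-5})\le\eta/2$. Suppose $n>4\eta^{-4}$. The law of $\lambda_1$ modulo $n$ has squared $\ell_2$-norm at most $1/(\eta n)$, and the matrix $(e(bxy/n))_{x,y\in\Z_n}$ has norm $\sqrt n$. So the second factor is at most $\eta^{-1}n^{-1/2}\le\eta/2$. Under the last hypothesis of the lemma only this second case occurs, and $i$ is not needed.
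\end{proof}

\subsection{Measures that pass the test}

\begin{proposition}\label{prop:subgroup}
Let $\Gamma=Q\times H$ with $m\Gamma=0$, and let $0<\delta\le1$. Let $\mu:\Gamma\to\mathbb R_{\ge0}$ satisfy \eqref{eq:mu} and $|Q|\,\mu^{*4}(0)\ge\delta$. Then some subgroup $V\le\Gamma$ has
\[
\mu(V)\ge1/D\quad\text{and}\quad|V|\le D|Q|,\qquad\text{where }D=(2/\delta)^{O(L)}
\]
and $L=\log\min\{m,2/\delta\}$. If all prime factors of $m$ exceed $(2/\delta)^{C}$, for a large absolute constant $C$, then we may take $L=1$.
\end{proposition}
\begin{proof}
Put $K=2/\delta$ and $A=\{v\in\Gamma:\mu(v)\ge\delta/(8|Q|)\}$. The set $A$ is invariant under units, including $-1$. Since $\mu$ has mass at most $1$, we have $|A|\le8|Q|/\delta$.

\emph{Small doubling.} In $|Q|\mu^{*4}(0)$, the terms with a specified variable outside $A$ contribute at most $\delta/8$. Also $\mu\le1/|Q|$ pointwise. So $a_1+\dots+a_4=0$ has at least $(\delta/2)|Q|^3$ solutions in $A$, and in particular $|A|\ge(\delta/2)^{1/3}|Q|$. Fact~\ref{fact:sets} gives $B\subseteq A$ with
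\[
\beta:=|B|/|A|\ge K^{-O(1)},\qquad|B-B|\le K^{O(1)}|B|.
\]
Let $S=B-B$, and let $c$ be the cost function of $B$ for this doubling bound.

\emph{Many cheap units.} Every $uB$ lies in $A$. By Cauchy--Schwarz,
\[
\E_u|B\cap uB|=\E_{u,u'}|uB\cap u'B|=\sum_{v\in A}\Pr_u[v\in uB]^2\ge\beta|B|.
\]
So the set $\Lambda_0$ of units with $|B\cap uB|\ge\beta|B|/2$ contains at least a $\beta/2$ fraction of all units. Let $u\in\Lambda_0$ and $B'=B\cap uB$. Then $|uB-B'|\le|S|\le K^{O(1)}|B'|$. By Ruzsa covering, $K^{O(1)}$ translates of $S$ cover $uB$. Hence $K^{O(1)}$ translates of $S+S$ cover $uS$, and $c(u)=O(\log K)$.

\emph{All scalars.} Let $u,u'$ be independent uniform units, and let $\xi\in\Z_m$ have order $n$. The Ramanujan sum $\E_ue(\xi u/m)$ has modulus $\prod_{p\mid n}(p-1)^{-1}$ if $n$ is squarefree, and it vanishes otherwise. Therefore
\[
m\sum_a\Pr[u+u'=a]^2=\prod_{p\mid m}\big(1+(p-1)^{-3}\big)<3.
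\]
The set $\Lambda=\Lambda_0+\Lambda_0$ contains $u+u'$ with probability at least $(\beta/2)^2$. By Cauchy--Schwarz, $|\Lambda|\ge(\beta/2)^4m/3$. Its elements have cost $O(\log K)$. Lemmas~\ref{lem:cost} and~\ref{lem:scalars} now show that every scalar has cost $O(\log^2K)$, or $O(\log K)$ if all prime factors of $m$ exceed $K^C$. The bound $O(\log K\log m)$ holds by Lemma~\ref{lem:cost} alone. In every case, all costs are $O(L\log K)$.

\emph{The subgroup.} Lemma~\ref{lem:cost} gives a coset $V_0+v$ with $|V_0|\le D_0|Q|$ and $\mu(V_0+v)\ge1/D_0$, where $D_0=K^{O(L)}$. Let $n$ be the order of $v$ modulo $V_0$. As $u$ ranges over the units, $V_0+uv$ ranges over $|\Z_n^\times|\ge\sqrt{n/2}$ distinct cosets. They all have the same $\mu$-mass, so $n\le2D_0^2$. Take $V=V_0+\langle v\rangle$.
\end{proof}

\begin{remark}\label{rem:three}
The proposition also holds with $\mu^{*3}$ in place of $\mu^{*4}$. The same pruning leaves $(\delta/2)|Q|^2$ solutions of $a_1+a_2+a_3=0$. Then $|A|\ge(\delta/2)^{1/2}|Q|$, and Cauchy--Schwarz gives $(\delta/2)^2|Q|^4/|A|$ additive quadruples. The rest is unchanged. So the lower bounds in Theorem~\ref{thm:main} hold with three points $x_i$ instead of four.
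\end{remark}

\section{From Subgroups to Homomorphisms}\label{sec:round}

For a subgroup $V\le Q\times H$, let $Q_V$ be its projection to $Q$, and let $H_V=\{h:(0,h)\in V\}$. Put $R(V)=[Q:Q_V]\cdot|H_V|$. Then $R(V)=1$ exactly when $V$ is the graph of a homomorphism $Q\to H$.

\begin{lemma}[Defects have small rank]\label{lem:summand}
There are a direct summand $H_1$ of $H$ and a homomorphism $\theta_0:Q\to H$ such that $h-\theta_0(y)\in H_1$ for all $(y,h)\in V$. For each prime $p$, the $p$-rank of $H_1$ is at most the exponent of $p$ in $R(V)$.
\end{lemma}
\begin{proof}
Everything splits into $p$-parts, so assume that $Q$ and $H$ are $p$-groups. We induct on $R(V)$, the case $R(V)=1$ being clear. It suffices to find a decomposition $H=C\oplus H'$ with $C$ cyclic or zero, and a subgroup $V'\le Q\times H'$ that contains the image of $V$ and has $R(V')<R(V)$. We then add $C$ to the summand obtained for $V'$. Fix a basis $(b_i)$ of $H$, with $b_i$ of order $p^{j_i}$.

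Suppose $H_V\ne0$. Take $h\in H_V$ of order $p$, and write $h=\sum_{i\in I}a_ip^{j_i-1}b_i$ with $p\nmid a_i$. Let $j=\min_{i\in I}j_i$ and $g=\sum_{i\in I}a_ip^{j_i-j}b_i$. Then $g$ has order $p^j$, and it can replace a basis element $b_i$ with $i\in I$ and $j_i=j$. So $C=\langle g\rangle$ is a direct summand, and it contains $h=p^{j-1}g$. Let $V'$ be the image of $V$. It has the same projection to $Q$ and a smaller intersection with the second factor.

Suppose $H_V=0$. Then $V$ is the graph of a homomorphism $\psi:Q_V\to H$, and $Q_V\ne Q$. Choose $y\notin Q_V$ with $py\in Q_V$. Write $\psi(py)=g+ph$, where $g$ is the sum of those terms in the basis expansion whose coefficients are prime to $p$. Either $g=0$, or $g$ can replace a basis element of largest order that occurs in it. So $H=\langle g\rangle\oplus H'$ for some $H'$. Let $\pi$ be the projection to $H'$. Since $\pi\psi(py)=p\,\pi(h)$, the map $\pi\psi$ extends to $Q_V+\langle y\rangle$ by $y\mapsto\pi(h)$. Let $V'$ be the graph of this extension.
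\end{proof}

As in~\cite{MR}, we will use that evaluation at a point is a homomorphism on $\Hom(Q,H)$. A uniform homomorphism therefore takes each of its possible values at that point equally often.

\begin{proposition}[Rounding]\label{prop:round}
Let $\mu$ be supported on admissible pairs and satisfy \eqref{eq:mu}. Suppose a subgroup $V$ has $\mu(V)\ge1/D$ and $|V|\le D|Q|$. Let $d\ge0$ and $J\ge\prod_{p\le D^2}|p^dQ_p|$. Then some $\theta\in\Hom(Q,H)$ satisfies
\[
\mu(\gr\,\theta)\ge J^{-(d+1)}D^{-(6d+3)}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:mu}, $[Q:Q_V]\le D$. Hence $|H_V|\le D^2$ and $R:=R(V)\le D^3$, and every prime dividing $R$ is at most $D^2$. Take $H_1$ and $\theta_0$ from Lemma~\ref{lem:summand}, and put $n=\prod_{p\mid R}p^d$. Only primes dividing $R$ divide $|H_1|$, and $|H_1[n]|\le R^d\le D^{3d}$.

Decompose $Q$ into cyclic factors of prime power order. Let $Q_1$ be the sum of the factors of order $p^j$ with $p\mid R$ and $j>d$, and let $Q_2$ be the sum of the rest. Since $j\le(j-d)(d+1)$ for $j>d$, we have $|Q_1|\le J^{d+1}$. Every homomorphism $Q_2\to H_1$ has its image in $H_1[n]$.

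Let $(y,h)\in V$ be admissible, write $y=y_1+y_2\in Q_1\oplus Q_2$, and put $g=h-\theta_0(y)\in H_1$. By admissibility, $g$ is the value at $y$ of a homomorphism $Q\to H$. Projecting to the summand $H_1$, we get a homomorphism $\psi:Q\to H_1$ with $\psi(y)=g$. Fix one, and \emph{tag} the pair $(y,h)$ by $(y_1,g_1)$, where $g_1=\psi(y_1)$.

We count the tags. Let $(y',h')\in V$ be the component of $(y,h)$ at the primes dividing $R$. Then $g=h'-\theta_0(y')$ and $ny'=ny_1$. Since $(ny_1,nh')\in V$, the element $nh'$ lies in a coset of $H_V$ determined by $y_1$. So, given $y_1$, there are at most $|H_V|$ choices for $ng_1=ng=nh'-\theta_0(ny_1)$. This leaves at most $|H_V|\,|H_1[n]|$ choices for $g_1$. In total there are at most $J^{d+1}D^{3d+2}$ tags.

Fix a tag $(y_1,g_1)$ whose pairs have total mass at least $J^{-(d+1)}D^{-(3d+3)}$. Fix $\theta_1\in\Hom(Q_1,H_1)$ with $\theta_1(y_1)=g_1$, and choose $\theta_2\in\Hom(Q_2,H_1)$ uniformly. For a pair with this tag, $\theta_2(y_2)$ is uniform on a subgroup of $H_1[n]$ that contains $\psi(y_2)=g-g_1$. So the pair lies on the graph of $\theta=\theta_0+(\theta_1\oplus\theta_2)$ with probability at least $D^{-3d}$. Averaging over $\theta_2$ completes the proof.
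\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Lemma~\ref{lem:upper}, and the last assertion is \eqref{eq:d0}. For the lower bound we use only the following two hypotheses, where $C$ is a large absolute constant:
\begin{equation}\label{eq:hyp}
\E_z\delta_z\ge\delta,\qquad r(p,d)\le t\ \text{ for all primes }p\le P(\delta):=2^{C\log^2(2/\delta)}.
\end{equation}
By Lemma~\ref{lem:J} and Markov's inequality, $J(z)>4/\delta$ with probability less than $\delta/2$. So some $z$ has $\delta_z\ge\delta/2$ and $J(z)\le4/\delta$. Let $\mu$ be the associated measure on $Q\times H[m]$.

By Lemma~\ref{lem:measure}, Proposition~\ref{prop:subgroup} applies with $\delta/2$ in place of $\delta$. It gives a subgroup $V$ with $D=(2/\delta)^{O(L)}$, where $L=1$ is allowed under the large-prime hypothesis. Since $L\le\log(2/\delta)$, we have $D^2\le P(\delta)$. So Proposition~\ref{prop:round} applies with $J=4/\delta$. By the second part of Lemma~\ref{lem:measure},
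\[
\alpha(f)\ge(\delta/4)^{d+1}D^{-(6d+3)}\ge(\delta/2)^{O((d+1)L)}.\qedhere
\]
\end{proof}

\section{Lower Bounds}\label{sec:lower}

The hard functions divide a random character by $p$. Rounded division also underlies the counterexample to BLR in~\cite{BCLR}. Here we randomize it so that it fools every test.

\begin{proposition}\label{prop:lower}
Let $p$ be a prime and $\ell\ge1$, and suppose $r(p,d)\ge k+\ell$. Suppose $H$ has a direct summand $C_1\oplus\dots\oplus C_\ell$, where each $C_i$ is a cyclic $p$-group of order at least $\exp(\bG_p)$. (This is automatic for $\ell=1$.) Then every $k$-query test accepts some $f$ with $\alpha(f)\le p^{-d\ell}$ with probability at least $p^{-k\ell}/4$.
\end{proposition}
\begin{proof}
Let $B$ be the summand of $\bG$ formed by its $r=r(p,d)$ cyclic $p$-factors of order greater than $p^d$. Each $\Hom(B,C_i)$ can be identified with the dual group $\widehat B$. We view its elements as functions on $G$ through the projection $G\to B$.

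\emph{The function.} Choose $\chi_1,\dots,\chi_\ell\in\widehat B$ independently and uniformly. Regard $C_i$ as the integers modulo $|C_i|$. For each $x$ and $i$ independently, let $f_i(x)$ be a uniform choice among the $p$ elements $h\in C_i$ with $\chi_i(x)-ph\in\{0,\dots,p-1\}$. Put $f=(f_1,\dots,f_\ell)$. Call the outcome \emph{good} if the $\chi_i$ are linearly independent in $\widehat B/p\widehat B\cong\F_p^r$.

\emph{Good outcomes have small agreement.} Let $\varphi\in\Hom(G,H)$ have components $\varphi_i$ in $C_i$. The restrictions to $B$ of the maps $\chi_i-p\varphi_i$ are still independent modulo $p\widehat B$. All cyclic factors of $\widehat B$ have order at least $p^{d+1}$, so these restrictions generate a group of size at least $p^{(d+1)\ell}$. By duality, the image of the homomorphism $(\chi_i-p\varphi_i)_i$ is at least this large. Wherever $f=\varphi$, that homomorphism takes one of $p^\ell$ values. Hence $\agr(f,\varphi)\le p^{-d\ell}$.

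\emph{Good outcomes are often accepted.} Fix the coins of the test, and assume it never repeats a query. Let $\tau$ be the transcript of a run on some homomorphism $\varphi^0\in\widehat B^\ell$, so that $\tau$ is accepting. Let $A\le\widehat B$ consist of the characters that vanish at the queries of $\tau$. A uniform $\varphi\in\widehat B^\ell$ produces $\tau$ with probability $q_\tau=[\widehat B:A]^{-\ell}$, and $\sum_\tau q_\tau=1$.

With the same probability $q_\tau$, we have $\chi_i\in p\varphi_i^0+A$ for all $i$. Condition on this event. The group $\widehat B/A$ is dual to a group with $k$ generators, so the image of $A$ in $\widehat B/p\widehat B$ has dimension at least $r-k\ge\ell$. The classes of the $\chi_i$ are independent and uniform in this image. The outcome is therefore good with probability at least $\prod_{j\ge1}(1-p^{-j})>1/4$. Given the $\chi_i$, the function $f$ equals $\varphi^0$ at all the queries with probability at least $p^{-k\ell}$.

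Thus, with probability at least $q_\tau p^{-k\ell}/4$, the outcome is good and $f$ produces $\tau$. Sum over $\tau$ and average over the coins. Some good $f$ is then accepted with probability at least $p^{-k\ell}/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Apply Proposition~\ref{prop:lower} with $p=2$ and $d=j-1$. The acceptance probability is at least $2^{-k\ell-2}\ge\delta$, and the agreement is at most $2^{-(j-1)\ell}=\delta^{(j-1)/(k+2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose $t(\mathcal F)\ge k+1$. Then there is a prime $p$ such that, for every $d$, some pair in $\mathcal F$ has $r(p,d)\ge k+1$. By Proposition~\ref{prop:lower} with $\ell=1$, a common soundness function would satisfy $\varepsilon(p^{-k}/4)\le p^{-d}$ for every $d$. This is impossible.

Conversely, suppose $t=t(\mathcal F)$ is finite. For each prime $p$, choose $d_p$ such that $r(p,d_p)\le t$ throughout $\mathcal F$. We use $\test_t$, which does not depend on these choices. Given $\delta$, let $d(\delta)=\max_{p\le P(\delta)}d_p$. If $f$ is accepted with probability at least $\delta$, then \eqref{eq:hyp} holds with $d=d(\delta)$. Hence
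\[
\alpha(f)\ge(\delta/2)^{C(d(\delta)+1)\log(2/\delta)},
\]
and this bound depends only on $\delta$ and $\mathcal F$.
\end{proof}

\end{document}
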